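\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\<{\langle}
\def\>{\rangle}
\def\e{\varepsilon}
\def\hgt{\operatorname{ht}}

\begin{document}

\title[Automatic mapping tori]{The classification of automatic mapping tori of free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an automorphism of a finitely generated free group $F$. We prove that $F\rtimes_\phi\Z$ is automatic if and only if it avoids a certain type of finite configuration, modelled on Gersten's example. It follows that among free-by-cyclic groups automaticity is decidable and invariant under quasi-isometry, and that every CAT(0) free-by-cyclic group is automatic.
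\end{abstract}

\maketitle

Each automorphism $\phi$ of a finitely generated free group $F$ has a mapping torus $F\rtimes_\phi\Z$. We call such groups {\em free-by-cyclic}. The purpose of this paper is to determine which of them are automatic.

Two large families have long been known to be automatic. One consists of the groups with no subgroup $\Z^2$, which are hyperbolic by work of Bestvina--Feighn \cite{BF} and Brinkmann \cite{Bri}. The other consists of the groups that come from surface homeomorphisms, which were treated by Epstein and Thurston \cite{E+}. Moreover, every free-by-cyclic group passes the best-known test for automaticity: it satisfies a quadratic isoperimetric inequality. This was proved by Macura \cite{Mac} for polynomially growing $\phi$, and by Bridson and Groves first for positive $\phi$ \cite{BG1} and then in general \cite{BG2}.

Nevertheless there are exceptions. Gersten \cite{Ge} showed that the mapping torus of $[a\mapsto a,\ b\mapsto ab,\ c\mapsto a^2c]$ is not CAT(0), and work of Brady, Bridson and Reeves, reported in \cite{BG1}, shows that it is not automatic. Bridson and Vogtmann \cite{BV} asked for a classification of the automorphisms whose mapping tori are automatic, and of those whose mapping tori are CAT(0). Since then, CAT(0) structures have been found for several families \cite{HW}, \cite{BK}, \cite{Ly}, \cite{De}, Munro and Petyt \cite{MP} have obstructed cocompact cubulation for others, and Bongiovanni, Ghosh, G\"ultepe and Hagen \cite{BGGH} have characterised the hierarchically hyperbolic examples. We settle the question of automaticity.

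In Gersten's group the elements $t$, $ta$ and $ta^2$ are conjugate, and yet the second lies midway between the other two in $\<a,t\>\cong\Z^2$. With this in mind, define a {\em Gersten set} in a group $G$ to be a finite non-empty subset $S$ such that every $x\in S$ satisfies an equation
$$
x^{p+q}=y^pz^q\qquad(p,q\ge1),
$$
where $y$ and $z$ are conjugates of elements of $S$ and $\<y,z\>\cong\Z^2$.

\begin{mainthm}
Let $\phi$ be an automorphism of a finitely generated free group $F$ and let $G=F\rtimes_\phi\Z$. The following are equivalent.
\begin{enumerate}
\item $G$ is automatic.
\item $G$ is quasi-isometric to an automatic group.
\item $G$ does not contain a Gersten set.
\item Every subgroup of $G$ that is the mapping torus of a linearly growing free group automorphism is automatic.
\end{enumerate}
\end{mainthm}

\begin{corA}
A free-by-cyclic group is automatic if it is quasi-isometric to a {\rm CAT(0)} space, or if it acts properly by semisimple isometries on a complete {\rm CAT(0)} space.
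\end{corA}

\begin{corB}
There is an algorithm that, given $\phi$, decides whether or not $F\rtimes_\phi\Z$ is automatic.
\end{corB}

In particular, Gersten's group is not even quasi-isometric to a CAT(0) space. On the other hand, there are automatic free-by-cyclic groups that are not CAT(0) (Example \ref{example}). We do not classify the free-by-cyclic groups that are CAT(0), nor those that are biautomatic.

Most of the work lies in constructing automatic structures. A free-by-cyclic group is assembled from products $F'\times\Z$ in three stages: gluing along planes gives linear growth, gluing repeatedly along lines gives polynomial growth of higher degree, and the general group is hyperbolic relative to the pieces so obtained. At each stage there are natural normal forms, and the difficulty is one of timing. The paths to neighbouring elements may stay close together while the lag between them grows each time they cross a piece. We show that the lag can be removed by a finite automaton, provided that perturbations of the endpoint die away as one follows a path backwards. It remains to arrange this decay. In linear growth we do so by shearing the products, which is possible when there is no Gersten set. In higher degree every edge group is Morse on one side, and we show that this gives decay with no further hypothesis.

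Section \ref{sec:based} introduces automatic structures based at a subgroup. In Section \ref{sec:obstruction} we show that Gersten sets obstruct automaticity. Section \ref{sec:sync} contains the Synchronisation Lemma, from which we deduce two combination theorems in Section \ref{sec:comb}. Section \ref{sec:morse} concerns Morse elements in arbitrary automatic groups. These tools are applied to linear growth in Section \ref{sec:linear} and to polynomial growth in Section \ref{sec:poly}. The Main Theorem and its corollaries are assembled in Section \ref{sec:proof}.

\section{Automatic Structures Based at a Subgroup}\label{sec:based}

Groups are finitely generated and carry word metrics, denoted $d$. An {\em alphabet} is a finite set with a map to the group under discussion; letters are allowed to represent the identity. A word $w$ has length $|w|$ and value $\overline w$. We write $w(n)$ for its prefix of length $n$, with $w(n)=w$ if $n\ge|w|$.

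\begin{definition}[Based structures]
Let $A$ be a subgroup of $G$. A {\em structure on $G$ based at $A$} is a regular language $L$ with the following two properties. First, each $g\in G$ has a unique expression $g=a\overline w$ with $a\in A$ and $w\in L$. We write
$$
\pi(g)=a,\qquad \ell(g)=|w|,\qquad g(n)=a\overline{w(n)},
$$
and call $n\mapsto g(n)$ the {\em path of $g$}. Secondly, there is a constant $K$ such that for all $g,h$ and $n$,
\begin{equation}\label{FT}
d(g(n),h(n))\le K\,d(g,h),\qquad |\ell(g)-\ell(h)|\le K\,d(g,h).
\end{equation}
\end{definition}

It suffices to check \eqref{FT} when $d(g,h)=1$. This is a version of the automatic coset systems studied in \cite{HH} and \cite{HHRS}. A group is automatic if and only if it has a structure based at the trivial subgroup \cite[2.3.5, 2.3.9, 2.5.1]{E+}.

By changing one word, we always arrange that $L$ contains the empty word. Then $\pi$ is a retraction onto $A$. It is Lipschitz for a word metric on $A$, because $\pi(g)^{-1}\pi(h)$ takes only finitely many values when $d(g,h)=1$. In particular $A$ is undistorted.

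\begin{lemma}[Coherence]
After increasing $K$, we have $d(g(n),g(n+1))\le K$ for all $g$ and $n$, and
\begin{equation}\label{coh}
|\ell(h)-n|\le K,\quad d(h(m),g(m))\le K\qquad\text{if $h=g(n)$ and $m\le n\le\ell(g)$.}
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is clear. If $g=a\overline w$, then since $L$ is regular there is a word $v$ of uniformly bounded length with $w(n)v\in L$. Apply \eqref{FT} to $h$ and $h\overline v$.
\end{proof}

It follows that the paths of a based structure are uniform quasi-geodesics, and that $d(g,A)/K\le\ell(g)\le K\,d(g,A)$.

\begin{lemma}\label{compose}
Let $A\le H\le G$.
\begin{enumerate}
\item If $G$ has a structure based at $H$ and $H$ has one based at $A$, then $G$ has one based at $A$.
\item If $H$ has finite index in $G$, then $G$ has a structure based at $A$ if and only if $H$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), concatenate the languages, using disjoint alphabets. The new path of $g$ is the path of $\pi(g)$ in $H$ followed by the old path of $g$. Since $\pi$ is Lipschitz, both parts satisfy \eqref{FT}, and hence so does their concatenation.

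For (2), a finite transversal for $H\backslash G$ containing $1$ is a structure based at $H$, so (1) gives one implication. Conversely, given a structure on $G$, keep the words $s_1\cdots s_n$ that have value in $H$. Let $r_i$ be the representative of $H\overline{s_1\cdots s_i}$ and replace $s_i$ by a letter $(r_{i-1},s_i)$ of value $r_{i-1}\overline s_ir_i^{-1}$. This preserves regularity and moves paths a bounded distance.
\end{proof}

The {\em height} $\hgt(g)$ of $g\in F\rtimes_\phi\Z$ is its image in $\Z$.

\section{The Obstruction}\label{sec:obstruction}

The argument of this section uses finite automata only through \eqref{coh}. Adapting the terminology of Engel and Wulff \cite{EW}, we isolate what is needed.

\begin{definition}
A {\em coherent combing} of $G$ assigns to each $g\in G$ an integer $\ell(g)\ge0$ and a sequence $g(n)$, with $g(0)=1$ and $g(n)=g$ for $n\ge\ell(g)$, so that for some $K$ we have $d(g(n),g(n+1))\le K$, \eqref{FT} and \eqref{coh}. We may assume $\ell(1)=0$.
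\end{definition}

\begin{remark}\label{QI}
If $G$ is quasi-isometric to an automatic group or to a CAT(0) space, then it has a coherent combing. Indeed the paths of an automatic structure satisfy the required inequalities, and so, up to additive constants, do the unit speed geodesics issuing from a point of a CAT(0) space. Transport these paths to $G$ and correct their endpoints. The additive errors can be absorbed into $K$, because distinct elements of $G$ are at distance at least $1$.
\end{remark}

\begin{theorem}\label{obstruction}
Let $G$ be the fundamental group of a finite aspherical $2$-complex, and suppose that every subgroup $\Z^2\le G$ is undistorted. If $G$ has a coherent combing, then it does not contain a Gersten set.
\end{theorem}

Free-by-cyclic groups satisfy the hypotheses in the first sentence. Their natural presentations are aspherical, and the absence of distortion follows from an argument of Mitra \cite{Mi}. A subgroup $P\cong\Z^2$ has a basis $a,x$ with $a\in F$ and $\hgt(x)\ne0$. Conjugation by $x$ is a quasi-isometry of $F$ fixing $\<a\>$ pointwise, so it commutes up to bounded error with a nearest-point projection $\rho:F\to\<a\>$. Hence $x^ku\mapsto x^k\rho(u)$ is a Lipschitz retraction onto $P$ from the finite index subgroup $F\rtimes\<x\>$.

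For the rest of this section $G$ is as in Theorem \ref{obstruction} and has a coherent combing.

\subsection{Combing a plane}
Let $y,z$ be a basis for a subgroup $P\cong\Z^2$. Put $Q_n=\{y^iz^j:|i|,|j|\le n\}$ and let $\partial Q_n$ be the circuit bounding this square. A {\em $\kappa$-disc} is a map to $G$ from the vertex set of a triangulated disc that sends adjacent vertices to points at most $\kappa$ apart. The next lemma is a standard feature of flats of top dimension.

\begin{lemma}\label{disc}
For each $\kappa$ there is a constant $C_0$ such that if $n\ge C_0$ and $g\in G$, then every $\kappa$-disc with boundary $g\,\partial Q_n$ has a vertex within $C_0$ of $g$.
\end{lemma}

\begin{proof}
We may take $g=1$. Let $X$ be a contractible $2$-complex with vertex set $G$ on which $G$ acts freely and cocompactly. Extend the inclusion of $P$ to a $P$-equivariant cellular map $\mathbb R^2\to X$. The induced map $P\backslash\mathbb R^2\to P\backslash X$ is a homotopy equivalence, so the image of the fundamental cycle of the torus has non-zero coefficient on some $2$-cell. Fix a lift $e\subset X$ of that cell. For large $n$, the image of $[-n,n]^2$ is a $2$-chain with the same coefficient on $e$.

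A $\kappa$-disc with boundary $\partial Q_n$ extends to a $2$-chain with the same boundary, supported uniformly close to the vertices of the disc. The two chains are equal, since $X$ has no non-zero $2$-cycles.
\end{proof}

\begin{lemma}\label{plane}
There are constants $c\in(0,1)$ and $C$ such that the following hold for all large $n$, with $s=\lfloor cn\rfloor$.
\begin{enumerate}
\item We have $\ell\ge2s$ on $\partial Q_n$, and $d(h(s),h'(s))\ge n/C$ for some $h,h'\in\partial Q_n$.
\item If $\ell\ge s$ on $gQ_n$, then there exists $h\in gQ_n$ such that $|\ell(h)-\ell(g)-s|\le C$ and $d(h(m),g(m))\le C$ for all $m\le\ell(h)-s$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $P$ is undistorted, we can choose $c$ so that $d(1,\partial Q_n)\ge2Ks$. Then $\ell\ge2s$ on $\partial Q_n$. Both discs below are $\kappa$-discs, with $\kappa$ independent of $n$ and $g$, by \eqref{FT}.

(1) The points $h(j)$, with $h\in\partial Q_n$ and $j\ge s$, form an annulus joining $\partial Q_n$ to the circuit $\{h(s)\}$. By \eqref{coh} they are all at distance at least $s/K-1$ from $1$. Let $\delta$ be the diameter of this circuit and let $b$ be one of its points. Cap off the annulus using the translated paths $j\mapsto b\cdot(b^{-1}h(s))(j)$, which stay within $K\delta$ of $b$. For large $n$, Lemma \ref{disc} gives $K\delta\ge s/K-1-C_0$.

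(2) Form a disc from the points $h(\ell(h)-s)$ with $h\in gQ_n$, together with the collar of points $h(\ell(h)-j)$ with $h\in g\,\partial Q_n$ and $0\le j\le s$. The collar is at distance at least $Ks$ from $g$. So by Lemma \ref{disc}, some $h(\ell(h)-s)$ lies within $C_0$ of $g$. Now apply \eqref{FT} and \eqref{coh}.
\end{proof}

\subsection{Extremal stretching}
We prove Theorem \ref{obstruction}. Suppose that $S$ is a Gersten set. For an integer $m\ge0$ and a real number $\eta\ge0$, consider the pseudo-metric
$$
d_{m,\eta}(g,h)=\sqrt{d(g(m),h(m))^2+\eta^2(\ell(g)-\ell(h))^2}\ \le\ K(1+\eta)\,d(g,h).
$$
For $x\in G$ and $B>0$ define
$$
\Lambda_\eta(x)=\limsup_{n\to\infty}\ \frac1n\ \sup_{g,m}\big\{d_{m,\eta}(g,gx^n)\ :\ \ell(gx^i)\ge m+Bn\text{ for }0\le i\le n\big\}.
$$
This number does not depend on $B$. Indeed, given $B'>B$, fix $k\ge2B'/B$; a long segment that is admissible for $B$ can be cut into $k$ nearly equal segments that are admissible for $B'$, with the same $m$. It follows that $\Lambda_\eta$ is a conjugacy invariant, since the segment $g(uxu^{-1})^i$ stays at a fixed distance from the segment $gux^i$.

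We claim that $\max_S\Lambda_0>0$. Take conjugates $y,z$ of elements of $S$ that generate $\Z^2$. The points $h,h'$ of Lemma \ref{plane}(1) are joined by at most four straight segments of $\partial Q_n$, and the ends of one of these are at $d_{s,0}$-distance at least $n/4C$. Its length is at most $2n$ and tends to infinity with $n$, and it is admissible for $m=s$ and $B=c/3$. So $\Lambda_0(y)>0$ or $\Lambda_0(z)>0$, as claimed.

Fix $\eta>0$ so small that $\eta K\,d(1,x)<\max_S\Lambda_0$ for all $x\in S$. Let $\Lambda=\max_S\Lambda_\eta\ge\max_S\Lambda_0$, and let $x\in S$ attain this maximum. Write $x^r=y^pz^q$, with $r=p+q$, as in the definition of a Gersten set. Taking $B$ large, we find for infinitely many $n$ an element $g$ and an integer $m$ such that $d_{m,\eta}(g,gx^{rn})=\Lambda rn+o(n)$ and $\ell\ge m+n$ throughout the parallelogram
$$
\Pi=\{gy^iz^j:0\le i\le pn,\ 0\le j\le qn\}.
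$$
Map $\Pi$ to the Euclidean plane by
$$
\Phi(h)=\big(d(g(m),h(m)),\ \eta(\ell(h)-\ell(g))\big).
$$
Then $|\Phi(h)-\Phi(h')|\le d_{m,\eta}(h,h')$, with equality if $h'=g$. After passing to a subsequence, $\Phi(gx^{rn})/rn$ converges to a vector $\xi=(\xi_1,\xi_2)$ of length $\Lambda$. Our choice of $\eta$ gives $|\xi_2|<\Lambda$, so $\xi_1\ne0$.

Since $\Lambda_\eta(y)$ and $\Lambda_\eta(z)$ are at most $\Lambda$, we have, uniformly over $h=gy^iz^j\in\Pi$,
$$
|\Phi(h)|\le\Lambda(i+j)+o(n),\qquad |rn\xi-\Phi(h)|\le\Lambda(rn-i-j)+o(n).
$$
Externally tangent Euclidean discs meet in only one point, so $\Phi(h)=(i+j)\xi+o(n)$. Thus $\Phi(\Pi)$ lies within $o(n)$ of the line $\mathbb R\xi$, which is not vertical.

Now apply Lemma \ref{plane}(2) to a translate of $Q_{\lfloor n/2\rfloor}$ contained in $\Pi$. It provides two points of $\Pi$ whose images differ by $(0,\eta cn/2)+O(1)$. This contradiction proves Theorem \ref{obstruction}. \qed

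\section{The Synchronisation Lemma}\label{sec:sync}

We turn to the construction of automatic structures. The input in this section is a normal form that behaves well on each of its syllables, but in which small discrepancies of timing may accumulate.

\subsection{Syllables}
A {\em syllable} is a word containing a special letter $\#$, of value $1$, at its end and nowhere else. Consider two concatenations of syllables, each read as a path from some starting point in $G$. We call them {\em $K$-parallel} if their numbers of syllables differ by at most $K$ and, for every $j$, their $j$-th syllables have lengths differing by at most $K$ and trace synchronously $K$-close paths. A missing syllable is treated as the constant path at the endpoint.

\begin{remark}\label{tapes}
A finite automaton with two tapes can recognise $K$-parallel pairs with a given initial difference. It advances on both tapes together, waits on one tape at each $\#$ until the other catches up, and remembers the difference between the two current points. At the same time it can run given finite automata on the two words, remember the differences of position and of syllable length at a bounded number of recent markers, and compare corresponding syllables in shortlex order. The projection to one tape of the relation accepted by such a machine is a regular language.
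\end{remark}

Let $V$ be a finite set and let $Y=G\times V$. Give $Y$ the sum of the word metric on $G$ and the discrete metric on $V$. The group $G$ acts on $Y$ on the left.

\begin{definition}
A {\em syllabic normal form based at $A\le G$} is a family of disjoint regular languages $L_v$, $v\in V$, consisting of concatenations of syllables. We require that $\bigcup L_v$ be closed under deleting the last syllable, and that for each $y=(g,v)\in Y$ there be a unique expression $g=a\overline w$ with $a\in A$ and $w\in L_v$.

The {\em normal form} of $y$ is $w$, read from $a$. The {\em depth} $n(y)$ is the number of syllables of $w$. We write $y[j]$ for the point of $Y$ determined by $a$ and the first $j$ syllables of $w$, with $y[j]=y$ if $j\ge n(y)$.
\end{definition}

\begin{lemma}[Synchronisation Lemma]\label{sync}
Suppose that $G$ has a syllabic normal form based at $A$ with the following properties.
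\begin{enumerate}
\item[(N1)] For each $r$ there exists $K$ such that points of $Y$ at distance at most $r$ have $K$-parallel normal forms.
\item[(N2)] There is an integer $R\ge1$ such that for each $r$ there exists $k\ge1$ with $d(y[j],y'[j])\le R$ whenever $d(y,y')\le r$ and $0\le j\le n(y)-k$.
\end{enumerate}
Then $G$ has a structure based at $A$.
\end{lemma}

\begin{proof}
We shall make the paths pause at regular intervals, for lengths of time that keep neighbouring paths in step.

Take $k$ from (N2) with $r=3R$. Call $y$ a {\em checkpoint} if $k$ divides $n(y)$, and let $N_r(y)$ be the set of points of the same depth as $y$ and within $r$ of it. For a checkpoint $y$ of positive depth, let $y^-=y[n(y)-k]$ and let $c(y)$ be the total length of the last $k$ syllables of its normal form. By (N1) and (N2) there is an integer $\mu\ge1$ such that
\begin{equation}\label{step}
y'\in N_{3R}(y)\quad\Longrightarrow\quad (y')^-\in N_R(y^-)\ \text{ and }\ |c(y)-c(y')|\le\mu R.
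\end{equation}
We define an {\em arrival time} $\alpha$ and a {\em departure time} $\tau$ at checkpoints. Put $\tau=0$ at depth $0$, and then
$$
\alpha(y)=\tau(y^-)+c(y),\qquad
\tau(y)=2\mu R+\min_{y'\in N_{2R}(y)}\big(\alpha(y')+\mu\,d(y,y')\big).
$$
These functions are $A$-invariant. We claim that
\begin{equation}\label{lag}
|\tau(y)-\tau(y')|\le\mu R\qquad\text{for }y'\in N_R(y).
\end{equation}
Suppose that this holds at the previous checkpoint depth. By \eqref{step}, $|\alpha(y)-\alpha(y')|\le2\mu R$ for $y'\in N_{3R}(y)$. Hence the minimum defining $\tau(y)$ is unchanged if we take it over $N_{3R}(y)$, since no extra term is smaller than $\alpha(y)$. If $y'\in N_R(y)$ then $N_{2R}(y')\subseteq N_{3R}(y)$, so the triangle inequality gives $\tau(y)\le\tau(y')+\mu R$. By symmetry, \eqref{lag} follows. The same estimate on $\alpha$ shows that
$$
0\le\tau(y)-\alpha(y)\le2\mu R.
$$

Whenever a normal form reaches a checkpoint $y$ of positive depth, insert $\tau(y)-\alpha(y)$ copies of a new letter of value $1$. The padded word then leaves $y$ at time exactly $\tau(y)$. Fix $v\in V$ and let $L$ be the padded version of $L_v$.

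Let $d(y,y')\le1$. By (N2) and \eqref{lag}, the padded paths of $y$ and $y'$ leave corresponding checkpoints at times differing by at most $\mu R$, except perhaps during the last few syllables, whose number is uniformly bounded. Each syllable begins a bounded number of syllables after the start of the path or after a checkpoint where this estimate holds. Pauses are bounded, so (N1) implies that corresponding syllables begin at boundedly different times. A second application of (N1) gives \eqref{FT}.

It remains to prove that $L$ is regular. Let $y=(g,u)$ be a checkpoint. Its {\em germ} is the function $g^{-1}y'\mapsto\tau(y')-\tau(y)$ on $g^{-1}N_R(y)$. By \eqref{lag} there are finitely many germs. If $y$ has positive depth and $y^-=(h,u')$, then its {\em record} is the set of triples
$$
\big(g^{-1}y',\ h^{-1}(y')^-,\ c(y')-c(y)\big),\qquad y'\in N_{3R}(y).
$$
By \eqref{step} only finitely many triples occur. By (N1) and Remark \ref{tapes}, the normal forms of the checkpoints whose record contains a given triple form a regular language. So a finite automaton reading a normal form can know the record at each checkpoint as it reaches it. The formulae for $\alpha$ and $\tau$ show that the record of $y$ and the germ of $y^-$ determine both the germ of $y$ and the pause $\tau(y)-\alpha(y)$. Hence a finite automaton can also keep track of germs and check the pauses.
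\end{proof}

\section{Two Combination Theorems}\label{sec:comb}

\subsection{Graphs of groups}
Let $G$ be the fundamental group of a finite graph of finitely generated groups with vertex set $V$. For an oriented edge $e$ from $u$ to $v$, let $A_e\le G_v$ be the edge group and let $s_e\in G$ be the stable letter, which is trivial on a maximal tree. Thus $s_{\bar e}=s_e^{-1}$ and $s_eA_es_e^{-1}=A_{\bar e}$. Suppose that for every $e$ we are given a structure $L_e$ on $G_v$ based at $A_e$, with retraction $\pi_e$.

The vertices of the Bass--Serre tree correspond to the {\em vertex spaces} $gG_v\times\{v\}$, which partition $Y=G\times V$. We write $d_0$ for the metric on each vertex space given by a word metric on $G_v$. Choose a root $v_0\in V$. By the normal form theorem \cite{Se}, for each $(g,v)\in Y$ there is a unique expression
$$
g=a\,s_{e_1}\overline w_1\cdots s_{e_n}\overline w_n,
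$$
where $a\in G_{v_0}$, the edges $e_1,\dots,e_n$ form a path from $v_0$ to $v$, each $w_i\in L_{e_i}$, and $w_i$ is non-empty if $e_{i+1}=\bar e_i$. This is a syllabic normal form based at $G_{v_0}$, with syllables $s_{e_i}w_i\#$. Normal forms of this kind are used in the combination theorems of \cite{HHRS}.

Let $\sigma(y)=y[n(y)-1]$. This map sends each vertex space of positive depth to its parent in the rooted tree. Suppressing the second coordinate, and writing $b=as_{e_1}\overline w_1\cdots s_{e_n}$, it is given by
$$
\sigma(bh)=b\,\pi_{e_n}(h)\,s_{e_n}^{-1}\qquad(h\in G_v).
$$
So $\sigma$ is uniformly Lipschitz on vertex spaces, and maps each onto a coset of an edge group.

\begin{definition}
The structures $L_e$ are {\em contracting} if there are constants $m\ge1$, $\lambda<1$ and $C$ such that, for every choice of root,
$$
d_0(\sigma^my,\sigma^my')\le\lambda\,d_0(y,y')+C
$$
whenever $y$ and $y'$ lie in the same vertex space, of depth at least $m$.
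\end{definition}

\begin{theorem}\label{gog}
If the structures $L_e$ are contracting, then $G$ has a structure based at each vertex group.
\end{theorem}

\begin{proof}
Iterating the hypothesis gives $\theta<1$ and $C'$ such that
\begin{equation}\label{decay}
d_0(\sigma^jy,\sigma^jy')\le C'\big(\theta^jd_0(y,y')+1\big)
\end{equation}
for $y,y'$ in the same vertex space and $j\le n(y)$.

There are two kinds of {\em move} in $Y$: multiplying on the right by a generator of $G_v$ within a vertex space, and passing from $(g,u)$ to $(gs_e,v)$. Points at distance at most $r$ are connected by at most $r'$ moves, where $r'$ depends only on $r$.

It is enough to check (N1) for a single move. A move of the second kind adds or deletes a final syllable of the form $s_e\#$. If $y$ and $y'$ differ by a move of the first kind, then by \eqref{decay} the points $y[j]$ and $y'[j]$ are uniformly close in a common vertex space. Apart from their first and last letters, the $j$-th syllables trace the paths of these points in a translate of the structure $L_{e_j}$, so \eqref{FT} applies.

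For (N2), let $d(y,y')\le r$ and suppose that $i=n(y)-r'\ge0$. Every point in a chain of $r'$ moves from $y$ to $y'$ has depth at least $i$. Hence $y[i]$ and $y'[i]$ lie in the same vertex space, and $d_0(y[i],y'[i])\le2C'r'$. By \eqref{decay}, $d_0(y[j],y'[j])\le2C'$ once $i-j$ exceeds a bound depending only on $r$. Now apply Lemma \ref{sync}.
\end{proof}

\subsection{Relatively hyperbolic groups}
Rebbechi \cite{Re} and Antol\'\i n--Ciobanu \cite{AC} proved theorems of the following type for biautomatic peripheral subgroups. We need a version that assumes only automaticity.

\begin{theorem}\label{relhyp}
If $G$ is hyperbolic relative to automatic subgroups $P_1,\dots,P_m$, then $G$ is automatic.
\end{theorem}

\begin{proof}
Let $X$ be the finite symmetric generating set that defines $d$, and let $\widehat\Gamma$ be the Cayley graph for $\mathcal A=X\sqcup\bigsqcup(P_i\smallsetminus\{1\})$. An edge labelled from $P_i$ is said to {\em lie in} the left coset of $P_i$ containing its ends. The {\em size} of a letter or edge is its $d$-length. We use two results of Osin \cite[3.15, 3.23, 3.26]{Os}, in which closeness is measured by $d$.
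\begin{enumerate}
\item[(R1)] For each $r$ there exists $\e=\e(r)\ge1$ as follows. Let $p,q$ be paths in $\widehat\Gamma$ from $1$ to $r$-close endpoints. Suppose that each is a geodesic followed by at most one more edge, and that neither has two edges in the same coset. Then each vertex of $p$ is $\e$-close to a vertex of $q$. Each edge of $p$ of size greater than $\e$ lies in the same coset as an edge of $q$, and corresponding ends of these edges are $\e$-close.
\item[(R2)] There exists $\nu$ such that each vertex on a side of a geodesic triangle in $\widehat\Gamma$ is $\nu$-close to a vertex on one of the other sides.
\end{enumerate}

Fix a structure on each $P_i$ based at $1$. Order $\mathcal A$ by listing $X,P_1,\dots,P_m$ in turn, ordering each $P_i$ by the shortlex order on its language. Let $W_g$ be the shortlex least word over $\mathcal A$ with value $g$, and order $G$ by means of these words. Spell each letter of $W_g$ as a syllable, using the language of $P_i$ for letters from $P_i$. We shall show that this is a syllabic normal form, with $A=1$ and $Y=G$, to which Lemma \ref{sync} applies. Prefixes of least words are least, and we have:

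\smallskip
(a) {\em If $W_g$ has an edge in a coset $Q$, then that edge begins at the least element of $Q$.} Otherwise we could reach its endpoint by a smaller word.

\smallskip
{\em Proof of} (N1). Let $d(g,h)\le r$ and $\e=\e(r)$. The depths of $g$ and $h$ differ by at most $r$. Call an index $j$ {\em large} if the $j$-th edge of $W_g$ or of $W_h$ has size greater than $\e$. In that case (R1) and (a) show that the two $j$-th edges lie in the same coset, begin at the same point and end at $\e$-close points. So \eqref{FT} for $P_i$ controls the $j$-th syllables.

The remaining syllables have bounded length, so it suffices to bound $d(g[j],h[j])$. By symmetry we may assume $j\le n(g)$. Then $g[j]$ is $\e$-close to some $h[j']$, and $|j-j'|\le\e$ because both paths are geodesic. If no edge between positions $j$ and $j'$ has large index, then $d(g[j],h[j])\le\e+\e^2$. Otherwise, by following both paths from position $j$ to the nearest such edge, we get $d(g[j],h[j])\le\e+2\e^2$.

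\smallskip
{\em Proof of} (N2). Let $d(g,h)\le r$ and $j<n(g)-r-\nu$. By (R2), $g[j]$ is $\nu$-close to some $h[j']$, with $j'\ge j-\nu$. Applying (N1) to these two points bounds $d(g[i],h[i])$ for $i\le j-\nu$, independently of $r$.

\smallskip
{\em Regularity.} Now let $\e=\e(0)$. We first observe:

\smallskip
(b) {\em If $g$ is the least element of $Q=gP_i$ and $a\in P_i$ has size greater than $\e$, then $W_{ga}=W_ga$.} Indeed $W_g$ has no edge in $Q$, by (a). So (R1) applies to $W_ga$ and $W_{ga}$, and the latter has an edge in $Q$. This edge begins at $g$, and it must be the last edge of $W_{ga}$.

\smallskip
Suppose that $W=W_g$, but that $Wa\ne W_{ga}$ for some $a\in\mathcal A$. We claim that, for a uniform $K$, one of the following holds:
\begin{enumerate}
\item[(i)] some word $U<Wa$ is $K$-parallel to $Wa$ and has the same value;
\item[(ii)] $a\in P_i$, and some word $U<W$ is $K$-parallel to $W$ and has value in $\overline WP_i$;
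\item[(iii)] $a$ and the last letter of $W$ belong to the same $P_i$.
\end{enumerate}
If $a$ has size at most $\e$, then (i) holds with $U=W_{ga}$, by (N1). Otherwise $a$ lies in some $P_i$, and by (b) the least element $g_0$ of $gP_i$ is not $g$. If $d(g_0,g)\le\e$ then (ii) holds with $U=W_{g_0}$. If not, then (b) applied to $g_0$ gives (iii).

Conversely, for any word $W$, each of (i), (ii) and (iii) prevents $Wa$ from being least. Thus the least words are exactly those with no prefix $Wa$ satisfying one of these conditions. By Remark \ref{tapes}, their spellings form a regular language.
\end{proof}

\section{Morse Elements}\label{sec:morse}

An element $z\in G$ is {\em Morse} if $n\mapsto z^n$ is a quasi-geodesic and every quasi-geodesic from $z^i$ to $z^j$ is Hausdorff close to $\{z^i,\dots,z^j\}$, with a bound depending only on its quasi-geodesic constants. We need two known facts.
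\begin{enumerate}
\item[(M1)] Suppose that $G$ acts {\em acylindrically} on a simplicial tree, meaning that pointwise stabilisers of sufficiently long segments are trivial. Then every loxodromic element is Morse \cite[\S4]{DMS}, \cite{Si}.
\item[(M2)] If $z$ is Morse, then for every $C$ there exists $D$ such that each path of length at most $Cn$ from $1$ to $z^n$ passes within $D$ of some $z^i$ with $n/3\le i\le2n/3$, for all $n\ge2$ \cite[Proposition 3.24]{DMS}, \cite{ADT}.
\end{enumerate}

\subsection{Moving the base}
An automatic structure need not be compatible with left multiplication. The next proof shows that, far out along a Morse element $z$, it becomes compatible with left multiplication by a power of $z$.

\begin{proposition}[Rebasing]\label{rebase}
If $G$ is automatic and $z$ is Morse, then $G$ has a structure based at $\<z^N\>$ for some $N\ge1$.
\end{proposition}

\begin{proof}
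Fix a structure $L$ based at $1$ and a deterministic automaton accepting it. There is a constant $D$, and for each $r$ a constant $D'(r)$, such that:

\smallskip
$(*)$ {\em if the path of $g$ passes within $r$ of $z^m$, then it passes within $D$ of $z^n$ whenever $0\le n\le m-D'(r)$.}
\smallskip

\noindent To see this, follow the path of $g$ to a point nearest to $z^m$, then take a geodesic to $z^m$. This is a quasi-geodesic with constants independent of $r$, so it passes uniformly close to $z^n$. If $m-n$ is large compared with $r$, it does so before the final geodesic.

Let $U_n$ be the set of elements whose paths pass within $D$ of $z^n$. Consider the prefixes $u$ of words of $L$ with $d(\overline u,z^n)\le D$. By \eqref{FT} and \eqref{coh}, their lengths differ from $\ell(z^n)$ by at most $J=K+KD$. In particular there are finitely many of them, so the words of $L$ representing $U_n$ form a regular language. Define the {\em type} of $n$ to be the set of triples
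$$
\big(z^{-n}\overline u,\ \text{the state reached by }u,\ |u|-\ell(z^n)\big)
$$
arising from these prefixes. There are finitely many types. Choose $n<n'$ of the same type, so far apart that $N=n'-n\ge D'(D)$ and $\theta=\ell(z^{n'})-\ell(z^n)>0$. Put $c=z^N$, $U=U_n$ and $i_0=\ell(z^n)+J$.

An element $g\in U$ is represented by a word $uv\in L$ with $u$ as above. If $u'$ is a prefix giving the same triple for $n'$, then $u'v\in L$ represents $cg$. Therefore
\begin{equation}\label{shift}
\ell(cg)=\ell(g)+\theta,\qquad (cg)(i+\theta)=c\cdot g(i)\qquad(g\in U,\ i\ge i_0).
\end{equation}
This substitution is reversible, so $cU=U_{n'}$, and $U_{n'}\subseteq U$ by $(*)$. Every coset $\<c\>g$ meets $U$, by $(*)$ applied to $c^kg$ for large $k$. No coset is contained in $U$, by \eqref{shift} and the fact that $\ell\ge0$. Hence $\Omega=U\smallsetminus cU$ contains exactly one element of each coset. The words of $L$ representing $\Omega$ form a regular language, and we claim that this is a structure based at $\<c\>$.

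Suppose that $g,h\in\Omega$ and $d(g,c^jh)\le1$. By symmetry we may assume $j\ge0$. By \eqref{shift}, the path of $c^jh$ passes through $c^j\cdot h(i_0)$, so the path of $g$ passes within $K(i_0+1)$ of $c^j$. Since $g\notin U_{n'}$, the statement $(*)$ bounds $j$. Then \eqref{shift} bounds $|\ell(c^jh)-\ell(h)|$, and also bounds the distance from $(c^jh)(i)$ to $c^j\cdot h(i)$ for all $i$. Combined with \eqref{FT} for $g$ and $c^jh$, this proves the claim.
\end{proof}

\subsection{Projecting one line to another}

\begin{lemma}[Sublinear Projection]\label{sublinear}
Let $x,y\in G$ have infinite order, and suppose that at least one of them is Morse. Fix a structure on $G$ based at $\<x\>$. For each $\e>0$ there exists $C$ such that
$$
d(\pi(g),\pi(gy^n))\le\e n+C
$$
for all $n\ge0$ and all $g$ with $g\<y\>g^{-1}\cap\<x\>=1$.
\end{lemma}

\begin{proof}
Call a segment $g,gy,\dots,gy^n$ {\em high} if $\ell\ge n$ along it, and call $d(\pi(g),\pi(gy^n))$ its {\em displacement}. It suffices to find one $n\ge1$ for which all high segments of length $n$ have displacement at most $\e n$. Indeed, if $g$ is as in the statement, then the points $gy^i$ lie in distinct right cosets of $\<x\>$, so the number of them with $\ell<n$ is bounded independently of $g$. When we cut a long segment into pieces of length $n$, all but boundedly many are therefore high, and $\pi$ is Lipschitz on the rest.

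For $0\le m\le\min_i\ell(gy^i)$, let $\gamma_m$ be the path through the points $(gy^i)(m)$, $0\le i\le n$. It has length $O(n)$, and $\ell=m+O(1)$ along it.

Suppose that $x$ is Morse and that a high segment has displacement greater than $\e n$. Follow the path of $g$ from $\pi(g)$ to $g(n)$, cross along $\gamma_n$, and return along the path of $gy^n$ to $\pi(gy^n)$. This route has length $O(n)$. By (M2) it comes within $D$ of the middle third of the interval of $\<x\>$ between its ends, with $D$ independent of $n$ and $g$. But for large $n$, \eqref{coh} shows that the only points of the route within $D$ of $\<x\>$ are a bounded distance from its ends. This is a contradiction when $n$ is large.

Suppose instead that $y$ is Morse. Given a high segment, put $m=\min_i\ell(gy^i)-n$. Follow the path of $g$ backwards to $g(m)$, cross along $\gamma_m$, and follow the path of $gy^n$ to its end. This route has length $O(n)$, so by (M2) it comes within a uniform distance of some $gy^i$ with $n/3\le i\le2n/3$. For large $n$ this cannot happen on $\gamma_m$, where $\ell$ is too small. So $gy^i$ is close to the path of $g$ or of $gy^n$. By \eqref{coh}, $\pi(gy^i)$ is then uniformly close to $\pi(g)$ or to $\pi(gy^n)$. Subsegments of high segments are high, so the greatest displacement $\delta(n)$ of a high segment of length at most $n$ satisfies $\delta(n)\le\delta(2n/3)+O(1)$. Thus $\delta(n)=O(\log n)$.
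\end{proof}

\section{Blocks, Weights and Linear Growth}\label{sec:linear}

Our induction requires a property stronger than automaticity.

\begin{definition}
A free-by-cyclic group is {\em well-based} if for every element $x$ of non-zero height there is a structure based at $\<x^N\>$ for some $N\ge1$.
\end{definition}

By Lemma \ref{compose}, $N$ can be replaced by any positive multiple, well-based groups are automatic, and the property passes in both directions between a group and a subgroup of finite index.

\begin{lemma}\label{wellbased}
Let the free-by-cyclic group $G$ act acylindrically and without inversions on a tree. Suppose that the vertex stabilisers are well-based free-by-cyclic groups, with heights inherited from $G$, and that $G$ has a structure based at each of them. Then $G$ is well-based.
\end{lemma}

\begin{proof}
Lemma \ref{compose}(1) deals with elliptic elements and shows that $G$ is automatic. Loxodromic elements are Morse by (M1), so Proposition \ref{rebase} applies to them.
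\end{proof}

\subsection{Shearing a product}
The next lemma allows us to prescribe the retraction of $F\times\Z$ independently on finitely many families of planes. It uses counting functions in the manner of Brooks \cite{Bro}. Quasimorphisms play a similar role for graph manifolds in \cite{HRSS}.

\begin{lemma}[Shearing]\label{shear}
Let $a_1,\dots,a_k$ generate pairwise non-conjugate maximal cyclic subgroups of $F$. Let $P_j=\<a_j,t\>\le F\times\<t\>$, and let $\chi_j:P_j\to\Q$ be homomorphisms with $\chi_j(t)=1$. For each $i$ there is a structure on $F\times\<t\>$ based at $P_i$, and a constant $C$, such that if $gP_j\ne P_i$ and $b\in P_j$ then
$$
\pi(g)^{-1}\pi(gb)=a_i^{\,l}t^m,\qquad\text{where }|l|\le C\text{ and }|m-\chi_j(b)|\le C.
$$
\end{lemma}

\begin{proof}
In the Cayley tree of $F$, consider all translates of the axes of the $a_j$. They correspond bijectively to the cosets $g\<a_j\>$, and there is an integer $D$ such that no two of them share a segment of length $D$. Let $\|a_j\|$ be the translation length of $a_j$. To an oriented segment of length $D$ in a translate of the axis of $a_j$, assign the value $\pm\chi_j(a_j)/\|a_j\|$, according to its direction. Assign $0$ to all other segments of length $D$. The value of a segment depends only on its label. Let $q(g)$ be the integer part of the sum of the values of the subsegments of $[1,g]$.

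Multiplying $g$ on either side by a generator changes $q(g)$ by a bounded amount. The geodesic from $1$ to a point of an axis goes to the nearest point of the axis and then runs along it, so
\begin{equation}\label{count}
q(ga_j^n)-q(g)=n\chi_j(a_j)+O(1),
\end{equation}
uniformly in $g$ and $n$.

Write $g\in F$ as $\rho(g)u(g)$, where $\rho(g)\in\<a_i\>$ and $u(g)$ is the shortlex least word representing an element of $\<a_i\>g$. The Schreier graph of $\<a_i\>$ is a finite graph with trees attached. Hence the words $u(g)$ form a regular language, and if $g,g'$ are adjacent then either $u(g)$ and $u(g')$ have bounded length, or else $\rho(g)=\rho(g')$ and one word is obtained by adding a letter to the other.

In each word $u(g)=s_1\cdots s_n$, replace $s_r$ by a new letter of value $s_rt^{-\delta_r}$, where $\delta_r=q(s_1\cdots s_r)-q(s_1\cdots s_{r-1})$. A finite automaton can compute $\delta_r$ by remembering the last $D$ letters and the fractional part of the running sum. By the previous paragraph we obtain a structure based at $P_i$. Its retraction is
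$$
\pi(gt^m)=\rho(g)\,t^{m+q(u(g))}.
$$
Since $\rho$ is a nearest-point projection, its image on each coset $g\<a_j\>\ne\<a_i\>$ has uniformly bounded diameter. So $u(ga_j^n)$ differs from $u(g)a_j^n$ by a bounded factor on the left, and \eqref{count} completes the proof.
\end{proof}

\begin{corollary}\label{product}
$F\times\Z$ is well-based.
\end{corollary}

\begin{proof}
We may assume $F\ne1$. An element $x$ of non-zero height lies in some $P=\<a,t\>$ with $\<a\>$ maximal cyclic in $F$. There is a structure based at $P$, and $\<x\>\times\<a\>$ has finite index in $P$. Apply Lemma \ref{compose}.
\end{proof}

\subsection{Blocks and flats}
An automorphism is {\em UPG} if it grows polynomially and acts unipotently on $H_1(F)$. A UPG automorphism of bounded growth is inner. For the rest of this section, $\phi$ is UPG of linear growth.

In this case $G=F\rtimes_\phi\Z$ acts with finite quotient on a bipartite tree, which we call the {\em block tree}, with the following properties. This is due to Andrew--Martino \cite[Proposition 5.2.2]{AM} and Dahmani--Touikan \cite{DT}; see \cite[\S2.3]{Ng} for a statement in this form. We call the two kinds of vertices {\em blocks} and {\em flats}.
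\begin{itemize}
\item The stabiliser of a block $v$ is $F_v\times\<t_v\>$, where $F_v\le F$ is finitely generated and non-abelian, and $t_v$ has height $1$.
\item The stabiliser $P_w$ of a flat $w$ fixes every edge at $w$. It equals $\<a_w\>\times\<t_v\>$ for each neighbour $v$, where $\<a_w\>$ is a maximal cyclic subgroup of $F$.
\item Distinct neighbours $v,v'$ of a flat have $t_v\ne t_{v'}$. Distinct neighbours $w,w'$ of a block $v$ have $P_w\cap P_{w'}=\<t_v\>$.
\end{itemize}
The last item implies that the action is acylindrical. A flat $w$ has finitely many neighbours $v$, and the elements $t_v$ lie on the affine line of height $1$ in $P_w$. So it makes sense to say that one neighbour of $w$ lies {\em between} two others.

\begin{lemma}[Weights]\label{weights}
Suppose that $G$ has no Gersten set. Then there exist $\lambda<1$, a $G$-invariant positive function $\omega$ on blocks, and a $G$-invariant family of homomorphisms $\chi_{v,w}:P_w\to\Q$, one for each edge $vw$, such that $\chi_{v,w}(t_v)=1$ and
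$$
\omega(v)\,|\chi_{v,w}(t_{v'})|\le\lambda\,\omega(v')
$$
for every neighbour $v'\ne v$ of $w$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be a non-empty $G$-invariant set of blocks. Some orbit in $\mathcal S$ has no member lying between two members of $\mathcal S$. For otherwise the elements $t_v$, with $v$ running over orbit representatives for $\mathcal S$, would form a Gersten set. Starting with the set of all blocks, remove such an orbit and repeat. Numbering the orbits in decreasing order as they are removed, we obtain an invariant integer-valued function $r$ such that $r(v)<\max\{r(v'),r(v'')\}$ whenever $v$ lies between $v'$ and $v''$.

There are finitely many orbits of such triples. So if $M$ is a large integer and $\omega=M^r$, then at every flat the function $t_v\mapsto\omega(v)$ is strictly convex. Through each point of its graph there is a rational line passing strictly below all the other points. In other words, there is a homomorphism $\beta_{v,w}:P_w\to\Q$ with $\beta_{v,w}(t_v)=\omega(v)$ and $\beta_{v,w}(t_{v'})<\omega(v')$ for $v'\ne v$. Choose one for each orbit of edges and extend invariantly, which is possible because $P_w$ is abelian.

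Add a large integer to $\omega$, and the same multiple of the height to every $\beta_{v,w}$, so that all of the numbers $\beta_{v,w}(t_{v'})$ become positive. Then put $\chi_{v,w}=\beta_{v,w}/\omega(v)$. Only finitely many ratios $\beta_{v,w}(t_{v'})/\omega(v')$ occur, and they lie in $(0,1)$.
\end{proof}

\begin{proposition}\label{linear}
If $\phi$ is UPG of linear growth and $G$ has no Gersten set, then $G$ is well-based.
\end{proposition}

\begin{proof}
Consider the graph of groups given by the block tree. At a flat, each edge group is the whole vertex group, and we use the language consisting of the empty word. At a block $v$, representatives $w$ for the orbits of neighbours give pairwise non-conjugate maximal cyclic subgroups $\<a_w\>\le F_v$. We use the structures that Lemma \ref{shear} provides for the homomorphisms $\chi_{v,w}$.

We claim that these structures are contracting. Let $w$ be a flat with parent $v$ and grandparent $w'$. The group $P_w$ acts simply transitively on the vertex space of $w$, so two points of this space have the form $y$ and $y'=by$ with $b\in P_w$. Lemma \ref{shear} says that in the vertex space of $w'$,
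$$
d_0(\sigma^2y',\ t_v^m\,\sigma^2y)\le C,\qquad\text{where }|m-\chi_{v,w}(b)|\le C.
$$
Here $C$ is uniform. Suppose that $y$ and $y'$ were themselves obtained in this way, from a child $v'$ of $w$, so that $d_0(y',t_{v'}^{m'}y)\le C$. Then $\chi_{v,w}(b)=m'\chi_{v,w}(t_{v'})+O(1)$, and Lemma \ref{weights} gives
$$
\omega(v)|m|\le\lambda\,\omega(v')|m'|+O(1).
$$
The error is uniform, and $\omega(v)|m|$ is comparable with $d_0(\sigma^2y,\sigma^2y')$ up to uniform additive and multiplicative constants. Iterating, we see that a sufficiently high power of $\sigma$ satisfies the contraction inequality. The proposition now follows from Theorem \ref{gog}, Corollary \ref{product} and Lemma \ref{wellbased}.
\end{proof}

\section{Polynomial Growth of Higher Degree}\label{sec:poly}

By a {\em linear piece} of a group we mean a subgroup that is the mapping torus of a linearly growing free group automorphism.

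\begin{theorem}\label{poly}
If $\phi$ grows polynomially and no linear piece of $G=F\rtimes_\phi\Z$ contains a Gersten set, then $G$ is well-based.
\end{theorem}

\subsection{Conditioning the automorphism}
We are free to replace $\phi$ by a positive power, and by Corollary \ref{product} we may assume that $F$ has rank at least $2$. By Feighn and Handel \cite[Theorem 4.28]{FH}, building on \cite{BFH}, we may then represent $\phi$ by a completely split train track map $f:\Gamma\to\Gamma$. Write $f_\#(u)$ for the reduced image of a path $u$. As the growth is polynomial, $f$ fixes every vertex, and the edges can be oriented and ordered so that the following hold.
\begin{enumerate}
\item[(T1)] Each edge $E$ is either fixed or satisfies $f(E)=Eu_E$, where $u_E$ is a non-trivial closed path in earlier edges and $E\,u_E\,f_\#(u_E)\cdots f^n_\#(u_E)$ is reduced for all $n$.
\item[(T2)] Call a non-fixed edge $E$ {\em linear} if $f_\#(u_E)=u_E$. A reduced edge-path fixed by a positive power of $f_\#$ crosses only fixed and linear edges.
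\end{enumerate}
Property (T1) is \cite[Lemma 4.21]{FH}. For (T2), such a path is fixed by $f_\#$ \cite[Lemma 4.13]{FH}. It is therefore a concatenation of fixed edges and paths $Ew^k\bar E$, where $E$ is linear and $w$ is a path in earlier edges fixed by $f_\#$ \cite[Definition 4.7]{FH}. Now use induction.

Give fixed and linear edges {\em level} $1$. The level of any other edge $E$ is one more than the greatest level of an edge in $u_E$. Let $\Gamma^k$ consist of all vertices and all edges of level at most $k$. By (T1) and (T2), $f$ restricts to a homotopy equivalence of each component $\Delta$ of $\Gamma^k$. Let $G_\Delta\le G$ be the corresponding mapping torus.

We prove by induction on $k$ that $G_\Delta$ is well-based. If $k=1$, then $f|_\Delta$ is UPG of at most linear growth, so Corollary \ref{product} or Proposition \ref{linear} applies.

\subsection{Each edge has a Morse end}
Let $k\ge2$. In the topological mapping torus of $f|_\Delta$, the edges of level $k$ sweep out annuli. These split $G_\Delta$ as a graph of groups whose vertex groups are the groups $G_{\Delta'}$, for the components $\Delta'$ of $\Delta\cap\Gamma^{k-1}$. The Bass--Serre tree $T$, which we call the {\em level $k$ tree}, is obtained from the universal cover $\widetilde\Delta$ by collapsing the edges of lower level.

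With the appropriate sign convention, the elements of height $n\ge0$ correspond to the lifts of $f^n$ to $\widetilde\Delta$, and act on $T$ as those lifts do. The stabiliser of an edge $\widetilde E$ of $T$ is generated by the lift of $f$ that fixes the initial vertex of $\widetilde E$ in $\widetilde\Delta$.

\begin{lemma}\label{morseend}
The action on $T$ is acylindrical. Let $\widetilde E$ be an edge of $T$, with stabiliser $\<z\>$ and terminal vertex $\nu$. Then $\<z\>$ meets the stabiliser of every other edge at $\nu$ trivially, and $z$ is Morse in the stabiliser $G_\nu$.
\end{lemma}

\begin{proof}
Suppose that the stabilisers of two edges intersect non-trivially. Then a lift of some $f^n$ with $n\ge1$ fixes the initial vertices of both in $\widetilde\Delta$. By (T2), the path between these vertices crosses only edges of level $1$, so the two edges have the same initial vertex in $T$. This proves all but the last assertion.

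Write $G_\nu=G_{\Delta'}$, and take $z$ to be a lift of $f$. Suppose first that $k\ge3$, and let $o$ be the image of the terminal vertex of $\widetilde E$ in the level $k-1$ tree of $G_{\Delta'}$. The path $u_Ef_\#(u_E)$ is reduced and $u_E$ crosses an edge of level $k-1$. Hence the distance from $o$ to $z^2o$ is twice the distance from $o$ to $zo$, which is positive. So $z$ is loxodromic, and (M1) applies.

Now suppose that $k=2$. The group $\pi_1\Delta'$ is non-trivial, since it contains $u_E$. If $z$ commuted with a non-trivial element $a$ of it, then $z$ would fix a second edge $a\widetilde E$ at $\nu$, which is impossible. It follows that $f|_{\Delta'}$ is not inner, so $G_{\Delta'}$ has a block tree. It also follows that $z$ fixes no vertex of that tree. Again (M1) applies.
\end{proof}

\subsection{The inductive step}
Suppose that the vertex groups of $T$ are well-based. Let $H\le G_\Delta$ be the subgroup of elements whose height is divisible by $N$. It acts on $T$ with the same quotient graph, and its edge groups are the groups $\<z^N\>$. By Lemma \ref{compose}, we can choose $N$ so that each vertex group of $H$ has a structure based at each incident edge group. Fix any such structures.

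We claim that they are contracting, with $m=3$. Consider consecutive vertices $\nu_3,\nu_2,\nu_1,\nu_0$ on a path towards the root. On the vertex space of $\nu_3$, the map $\sigma^3$ is a composition of three uniformly Lipschitz maps. The first has image in a coset of an edge group. The second and third, which are performed at $\nu_2$ and $\nu_1$ respectively, each retract a coset of a cyclic edge group to the coset belonging to the next edge.

One of $\nu_1,\nu_2$ is the terminal vertex of the edge $\nu_1\nu_2$. By Lemma \ref{morseend}, the two edge groups in question at that vertex intersect trivially, and one of them is generated by a Morse element of the vertex group. So for any $\e>0$, Lemma \ref{sublinear} shows that the retraction performed there multiplies distances by at most $\e$, up to an additive constant. This constant is uniform, since the graph of groups is finite. Taking $\e$ small proves the claim.

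By Theorem \ref{gog} and Lemma \ref{wellbased}, $H$ is well-based, and hence so is $G_\Delta$. This completes the induction and proves Theorem \ref{poly}. \qed

\section{The Proof of the Main Theorem}\label{sec:proof}

It is trivial that (1) implies (2). Remark \ref{QI} and Theorem \ref{obstruction} show that (2) implies (3). A Gersten set in a subgroup is a Gersten set in $G$, so Theorem \ref{poly}, applied to each linear piece, shows that (3) implies (4).

Assume (4). By Theorem \ref{obstruction}, no linear piece of $G$ contains a Gersten set. The group $G$ is hyperbolic relative to a finite, possibly empty, collection of subgroups, each of which is the mapping torus of a polynomially growing automorphism of a finitely generated free group \cite{GL}, \cite{Gh}, \cite{DL}. (If $\phi$ grows polynomially, the collection is $\{G\}$.) These subgroups are automatic by Theorem \ref{poly}, so $G$ is automatic by Theorem \ref{relhyp}. Thus (4) implies (1). \qed

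\begin{proof}[Proof of Corollary A]
If $G$ is quasi-isometric to a CAT(0) space, then it has no Gersten set, by Remark \ref{QI} and Theorem \ref{obstruction}. In the other case we use Gersten's argument. Suppose that $S$ is a Gersten set, take $x\in S$ of greatest translation length $\|x\|$, and write $x^{p+q}=y^pz^q$. By the Flat Torus Theorem \cite[II.7.1]{BH}, translation length is a Euclidean norm on $\<y,z\>$. So $(p+q)\|x\|<p\|y\|+q\|z\|$, contrary to the choice of $x$.
\end{proof}

\begin{proof}[Proof of Corollary B]
There is a procedure that takes a finite presentation and halts exactly when the group is automatic \cite[Chapter 5]{E+}. Run it alongside a search for a Gersten set, together with the conjugators and exponents that witness it. Candidates can be checked using the solution to the word problem, because $\<y,z\>\cong\Z^2$ if and only if $y$ and $z$ commute and $y^{\hgt(z)}\ne z^{\hgt(y)}$. By the Main Theorem, exactly one of the two procedures halts.
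\end{proof}

In practice no search is needed. The absence of Gersten sets was used only to order the finitely many orbits of blocks in Lemma \ref{weights}, and whether this can be done is visible in the quotient of the block tree. It can always be done if no flat has more than two neighbours.

\begin{example}\label{example}
Delage \cite{De} showed that the mapping torus of
$$
[a\mapsto a,\ b\mapsto b,\ c\mapsto cu],\qquad u=[a,b],
$$
cannot act properly by semisimple isometries on a CAT(0) space. This group is an HNN extension of $\<a,b,cuc^{-1}\>\times\<t\>$ over $\<u,t\>$. Subdividing the Bass--Serre tree gives a block tree in which each flat has two neighbours. So the group is automatic.
\end{example}

\section{Glossary of Notation}

$\pi(g)$, $\ell(g)$, $g(n)$ -- the starting point, length and $n$-th point of the path of $g$ (Section \ref{sec:based}).

$\Lambda_\eta(x)$ -- the extremal rate of stretching along cosets of $\<x\>$ (Section \ref{sec:obstruction}).

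$n(y)$, $y[j]$ -- the depth of $y$, and the point reached after $j$ syllables (Section \ref{sec:sync}).

$\alpha$, $\tau$ -- arrival and departure times at checkpoints (Lemma \ref{sync}).

$\sigma$, $d_0$ -- the map deleting the last syllable, and the metric on vertex spaces (Section \ref{sec:comb}).

$\omega(v)$, $\chi_{v,w}$ -- the weight of a block, and its shear along a flat (Lemma \ref{weights}).

\end{document}
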